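\documentclass{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Rigidity of connected sums]{Scalar curvature rigidity of connected sums in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed orientable three-manifold that admits positive scalar curvature, we construct a metric of positive scalar curvature which cannot be enlarged without lowering the scalar curvature somewhere. For these manifolds, this answers Gromov's question on the existence of length extremal metrics. The necks of the connected sum are cut along barriers, which we obtain from stable $\mu$-bubbles without imposing any boundary condition.
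\end{abstract}

\maketitle

\section{Introduction}

Our starting point is the following theorem of Llarull.

\begin{theorem}[\cite{Ll}]
If a smooth metric $g$ on $\mathbb S^n$ satisfies $g\geqslant g_{\mathbb S^n}$ and $R_g\geqslant n(n-1)$, then $g=g_{\mathbb S^n}$.
\end{theorem}

Gromov \cite{G18} calls a metric $\bar g$ \emph{length extremal} if every smooth metric $g$ with
\begin{equation}\label{comp}
g\geqslant\bar g,\qquad R_g\geqslant R_{\bar g}
\end{equation}
has $R_g=R_{\bar g}$, and \emph{length rigid} if \eqref{comp} forces $g=\bar g$. In connection with Problem C of \cite{G18}, he asked whether every closed manifold that admits a metric of non-negative scalar curvature admits a length extremal one.

Llarull's theorem has been extended to manifolds with non-negative curvature operator and non-zero Euler characteristic \cite{GS}, to a conformally invariant setting \cite{Li}, and to convex hypersurfaces of odd dimension \cite{LSW}. Warped products with a logarithmically concave warping function were treated by spinors in \cite{CZ,BBHW} and by $\mu$-bubbles in \cite{G21,HLS}, and domains in them by Chai and Wang \cite{CW}. Recently the spin assumption in Llarull's theorem for distance non-increasing maps was removed \cite{WWXZ}, and small spherical caps were shown to be rigid without a metric comparison in the interior \cite{ZZ}.

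These results do not reach the neck of a connected sum, where the Ricci curvature has a negative eigenvalue and the warping function is not logarithmically concave. As far as we know, no length extremal metric was known on any closed three-manifold whose fundamental group contains a non-abelian free group, for instance on $(S^2\times S^1)\#(S^2\times S^1)$. Here is our main result.

\begin{theorem}\label{main}
Let $M$ be a closed orientable three-manifold that admits a metric of positive scalar curvature. Then $M$ admits a smooth length rigid metric of positive scalar curvature.
\end{theorem}

If $M$ admits no metric of positive scalar curvature, then every metric with $R\geqslant0$ is scalar flat \cite{KW}, and is therefore length extremal. So we have the following.

\begin{corollary}
Every closed orientable three-manifold that admits a metric of non-negative scalar curvature admits a length extremal one.
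\end{corollary}

By \cite{GL,Pe}, the manifold $M$ in Theorem \ref{main} is a connected sum of spherical space forms and copies of $S^2\times S^1$. Our metric $\bar g$ consists of round space forms joined by thin necks of the form
\begin{equation}\label{warp}
\bar g=\mathrm dt^2+\psi(t)^2g_{\mathbb S^2},\qquad \bar h:=2\psi'/\psi .
\end{equation}
Each half of a neck contains a long piece of a very narrow cone, on which $\psi'$ is a small positive constant.

Our use of $\mu$-bubbles in the cone resembles that of Chai and Wang \cite{CW}. They read off a prescribed mean curvature from the model, test the resulting stable $\mu$-bubble against the Gauss--Bonnet theorem and a calibration, and deal with degenerate ends by constructing barriers near them. Our manifolds are closed, so their capillary term is absent. The new difficulty is that nothing is known about $g$ at either end of the cone. We use the following notion of barrier.

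\begin{definition}\label{def}
Let $\bar g$ be given by \eqref{warp} on $I\times\mathbb S^2$, and let $g$ be another metric. An \emph{$\eta$-barrier} for $g$ is a smooth embedded sphere $\Sigma$ separating the two ends such that $H\leqslant\bar h$ and
\begin{equation}\label{bstab}
\int_\Sigma|\nabla f|^2+Kf^2\geqslant(1-2\eta)\int_\Sigma\psi^{-2}f^2\qquad\text{for all }f\in C^\infty(\Sigma).
\end{equation}
Here $K$ and $H$ are the Gauss and mean curvatures for $g$, and the normal points to the side containing the upper end.
\end{definition}

The definition is invariant under a common rescaling of $g$ and $\bar g$. A long cone always contains a barrier.

\begin{theorem}\label{barrier}
For each $\eta\in(0,\frac1{10}]$ there are $L,\varepsilon_0>0$ with the following property. Let $I$ be a closed interval of length $L$, and let $\psi'\equiv\varepsilon\in(0,\varepsilon_0]$ and $\max_I\psi=1$. Then every smooth metric $g$ on $I\times\mathbb S^2$ satisfying \eqref{comp} admits an $\eta$-barrier.
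\end{theorem}

We cut along the barriers, cap them off with conformally flat balls, and apply the conformally invariant form of Llarull's theorem \cite{Li,LSW}. This gives $g=\bar g$ on the round part of $M$. The capping condition refines Herzlich's condition $\int H^2\leqslant16\pi$ from \cite{He}. The outer part of a neck is modelled on the Majumdar--Papapetrou metrics \cite{HH}, and the vector field that we use there is their electric field. To carry the equality $g=\bar g$ into the necks, we prove a unique continuation property that holds in every dimension.

\begin{theorem}\label{hopf}
Let $g$ and $\bar g$ be smooth metrics satisfying \eqref{comp} near a closed two-sided hypersurface $S$. Suppose that $S$ has positive mean curvature for $\bar g$ with respect to a unit normal $N$, and that $g=\bar g$ on the side to which $N$ points. Then $g=\bar g$ in a neighborhood of $S$.
\end{theorem}

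The proof of Theorem \ref{main} uses that barriers are two-spheres, and it says nothing about Gromov's question in higher dimensions. It does cover some non-orientable manifolds; see Remark \ref{nonor}.

\

The paper has two further sections.

In Section \ref{sec:rig}, we define the metric $\bar g$, prove Theorem \ref{hopf}, and deduce Theorem \ref{main} from the existence of barriers.

In Section \ref{sec:bar}, we construct the barriers and prove Theorem \ref{barrier}.

\section{Rigidity in the presence of barriers}\label{sec:rig}

\subsection{Notations}
Geometric quantities refer to $g$ unless they carry a bar. The mean curvature is the trace of $\nabla N$. A prime denotes $\mathrm d/\mathrm dt$, and $\mathrm d\theta$ is the area element of the unit sphere $\mathbb S^2$. For $g\geqslant\bar g$ we set
\begin{itemize}
\item $J=\mathrm{dvol}_{\bar g}/\mathrm{dvol}_g\in(0,1]$;
\item $\zeta_i=|e^j\wedge e^k|_g\in(0,1]$ for $\{i,j,k\}=\{1,2,3\}$, where $e^1,e^2,e^3$ is a $\bar g$-orthonormal coframe, with $e^1=\mathrm dt$ on the necks;
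\item $Z=J\partial_t$ on the necks, so that $|Z|=\zeta_1\leqslant1$ and $\operatorname{div}Z=\bar hJ$.
\end{itemize}
Let $x_1,x_2,x_3\in(0,1]$ be the eigenvalues of $\bar g$ with respect to $g$. Then
\[
\sum_i\zeta_i^2=\sum_{i<j}x_ix_j\leqslant1+2x_1x_2x_3=1+2J^2 .
\]
The inequality is multilinear, so it suffices to check it at the vertices of $[0,1]^3$. It follows that
\begin{equation}\label{J}
1-J\leqslant\sum_i(1-\zeta_i),
\end{equation}
and the right-hand side vanishes only where $g=\bar g$.

For a map $\Theta$ to $\mathbb S^3$ whose differential has singular values $\lambda_i$, we write $\|\Lambda^2\mathrm d\Theta\|=\sum_{i<j}\lambda_i\lambda_j$. This is the trace norm of $\Lambda^2\mathrm d\Theta$.

\subsection{The model metric}\label{model}
We fix $\eta$ as in Lemma \ref{cap} below, then $L$ and $\varepsilon_0$ as in Theorem \ref{barrier}, and then a small $\varepsilon\leqslant\min\{\varepsilon_0,\eta,\frac1{4L}\}$. These are numerical constants.

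The manifold $M$ is obtained from finitely many space forms $\mathbb S^3/\Gamma$ by removing small balls and gluing the boundary spheres in pairs by isometries. For each space form, let $P\subset\mathbb S^3$ be the preimage of the set of centers. Choose one $s_0<\frac14$ so that, in each copy of $\mathbb S^3$, the balls $B(p,4s_0)$ with $p\in P$ are disjoint. We replace each $B(p,3s_0)$ by the same rotationally symmetric \emph{half-neck}, which is built in three steps.

\emph{Step 1.} Let $\alpha(s)$ be smooth and non-decreasing, with $\alpha=0$ for $s\leqslant s_0$ and $\alpha=s$ for $s\geqslant2s_0$. Define $r(s)$ by $\mathrm dr/\mathrm ds=\cos\alpha$ and $r=\sin s$ for $s\geqslant2s_0$. Note that $r(s_0)\geqslant\sin2s_0-s_0>0$. Let $\chi(s)$ be a smooth non-increasing function, equal to $1$ for $s\leqslant2s_0$ and to $0$ for $s\geqslant3s_0$. For a small $q>0$ we set, on the range where $r>0$,
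\[
U(s)=1+q\int_s^{3s_0}\frac{\chi}{r^2},\qquad \bar g=U^2(\mathrm ds^2+r^2g_{\mathbb S^2}).
\]
This metric is round for $s\geqslant3s_0$. It has the form \eqref{warp} with $\mathrm dt=U\mathrm ds$ and $\psi=Ur$. The function
\[
\Phi:=\psi(\cos\alpha-\psi')
\]
equals $q\chi$. For $s\leqslant s_0$ we have $\psi=q+cr$ with a constant $c=1+O(q)$, and $\psi'=1-q/\psi$. We choose $q$ so small that $\psi'>0$ throughout, that $\psi>2q$ at $s=s_0$, and that
\begin{equation}\label{small}
|\Phi'|/\psi^2\leqslant\tfrac14U^{-2}\qquad\text{for }2s_0\leqslant s\leqslant3s_0 .
\end{equation}

\emph{Step 2.} Below the level $\psi=(1+2\varepsilon)q$ we keep $\alpha=0$ and change $\Phi$. We let it be a smooth non-decreasing function of $\psi$, equal to $q$ for $\psi\geqslant(1+2\varepsilon)q$ and to $(1-\varepsilon)\psi$ for $\psi\leqslant q$. We continue $\psi$ downward as the solution of $\psi'=1-\Phi/\psi>0$. Where $\psi\leqslant q$ we have $\psi'=\varepsilon$. We keep a piece of length $Lq$ below the level $\psi=q$ and call it the \emph{cone}. Up to the scale $q$, it is as in Theorem \ref{barrier}.

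\emph{Step 3.} Translate $t$ so that the cone starts at $t=q$. On $[0,q]$ we set $\psi'(t)=\varepsilon\vartheta(t/q)$. Here $\vartheta$ is a fixed smooth odd function, positive on $(0,1]$ and equal to $1$ near $1$. For small $\varepsilon$, the scalar curvature
\begin{equation}\label{scal}
R_{\bar g}=2\,\frac{1-\psi'^2}{\psi^2}-4\,\frac{\psi''}{\psi}
\end{equation}
is positive there.

Let $X$ be the sphere $\mathbb S^3$ with all these half-necks, and call $X\cap\{s\geqslant3s_0\}$ its \emph{round part}. The group $\Gamma$ acts freely and isometrically on $X$. Since $\psi$ is even at $t=0$, the quotients $X/\Gamma$ glue to a smooth metric $\bar g$ on $M$.

Define a smooth map $\Theta:X\to\mathbb S^3$ as the identity on the round part, and by $\Theta(t,\theta)=\exp_p(\alpha\theta)$ on the half-neck at $p$. It is constant for $s\leqslant s_0$. On a half-neck, for $t\geqslant q$, we put
\[
\beta=\frac{\Phi}{\psi^2},\qquad \rho=\frac{\Phi'}{\psi^2},\qquad
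\sigma_1=\frac{\sin^2\alpha}{\psi^2},\qquad \sigma_2=\sigma_3=\frac{\alpha'\sin\alpha}{\psi}.
\]
On the round part we put $\beta=\rho=0$ and $\sigma_i=1$. Substituting the definition of $\Phi$ and comparing with \eqref{scal} gives
\begin{equation}\label{split}
R_{\bar g}=2\beta^2+4\rho+2(\sigma_1+\sigma_2+\sigma_3).
\end{equation}
We have $\sigma_i\geqslant0$. Also $\rho\geqslant0$, except in the zone $2s_0\leqslant s\leqslant3s_0$, where $\sigma_i=U^{-2}$ and \eqref{small} holds. Elsewhere on a half-neck $\beta>0$. Hence $R_{\bar g}>0$ on $M$.

\begin{lemma}\label{point}
Let $g$ satisfy \eqref{comp} on $X$. On the round part, and on the half-necks for $t\geqslant q$,
\[
W:=R_g-2\|\Lambda^2\mathrm d\Theta\|-2\beta^2\zeta_1^2-4\rho J\geqslant0 .
\]
On the round part, $W>0$ wherever $g\neq\bar g$.
\end{lemma}

\begin{proof}
The map $\Theta$ pulls back an orthonormal basis of two-forms to the forms $\sigma_i\,e^j\wedge e^k$. So $\|\Lambda^2\mathrm d\Theta\|\leqslant\sum\sigma_i\zeta_i$. By \eqref{split},
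\[
W\geqslant2\sum_i\sigma_i(1-\zeta_i)+4\rho(1-J).
\]
This is non-negative where $\rho\geqslant0$. Where $\rho<0$, it is at least $U^{-2}\sum(1-\zeta_i)$ by \eqref{J} and \eqref{small}. On the round part it equals $2\sum(1-\zeta_i)$.
\end{proof}

\subsection{Capping off a barrier}
For a function $\varphi$ on $\mathbb S^2=\partial B^3$, with harmonic extension $\tilde\varphi$, set
\[
\mathcal D(\varphi)=2\int_{B^3}|\nabla\tilde\varphi|^2+\int_{\mathbb S^2}\varphi^2\,\mathrm d\theta .
\]
Let $(\Sigma,\gamma)$ be a two-sphere, written as $\gamma=w^2g_{\mathbb S^2}$ by uniformization. By M\"obius invariance, $\mathcal D(w^{1/2}\phi)$ does not depend on the uniformizing map.

We use the sharp trace inequality of Escobar and Beckner \cite{Es,Be}, with the remainder term of Chen, Frank and Weth \cite{CFW}. In our notation it reads as follows. If $\int\varphi^4\,\mathrm d\theta=4\pi$, then $\mathcal D(\varphi)\geqslant4\pi$, and after a M\"obius transformation there is a constant $\lambda$ with
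\begin{equation}\label{cfw}
\|\varphi-\lambda\|_{L^4}^2\leqslant C\,(\mathcal D(\varphi)-4\pi).
\end{equation}

By H\"older's inequality, $\int_\Sigma a\phi^2\leqslant\mathcal D(w^{1/2}\phi)$ whenever $\int_\Sigma a^2\leqslant4\pi$. The function $a$ that arises on a barrier may violate this condition slightly. The next lemma shows that stability makes up for the loss.

\begin{lemma}\label{cap}
There is $\eta\in(0,\frac1{10}]$ with the following property. Let $(\Sigma,\gamma)$ be a smooth two-sphere such that
\begin{equation}\label{wstab}
\int_\Sigma2|\nabla f|^2+Kf^2\geqslant(1-3\eta)\int_\Sigma f^2\qquad\text{for all }f .
\end{equation}
Let $y:\Sigma\to[0,1]$ be measurable with $\int_\Sigma y=4\pi$, let $0\leqslant\varepsilon\leqslant\eta$, and put $a=y+\varepsilon(1-y)$. Then
\[
\int_\Sigma a\phi^2\leqslant\mathcal D(w^{1/2}\phi)\qquad\text{for all }\phi\in C^\infty(\Sigma).
\]
\end{lemma}

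\begin{proof}
Here $C$ denotes numerical constants, $|\cdot|$ is the area for $\gamma$, and $|\cdot|_0$ is the round area. Let $e=\int_\Sigma(1-y)=|\Sigma|-4\pi$. Taking $f=1$ in \eqref{wstab} gives $e\leqslant C\eta$. Expanding the square gives
\[
\int_\Sigma a^2\leqslant4\pi-\frac12\int_\Sigma y(1-y)+\varepsilon^2e .
\]

Suppose that the conclusion fails for some $\phi$. Put $\varphi=w^{1/2}\phi$ and normalize so that $\int_\Sigma\phi^4=\int\varphi^4\,\mathrm d\theta=4\pi$. From $2a\phi^2=a^2+\phi^4-(a-\phi^2)^2$ we get
\[
(\mathcal D(\varphi)-4\pi)+\frac12\int_\Sigma(a-\phi^2)^2+\frac14\int_\Sigma y(1-y)<\frac12\varepsilon^2e .
\]
In particular $e>0$. Choose the uniformizing map as in \eqref{cfw}. The normalization gives $||\lambda|-1|\leqslant C\varepsilon\sqrt e$, so
\[
\int_\Sigma(\phi^2-w^{-1})^2=\int(\varphi^2-1)^2\,\mathrm d\theta\leqslant C\varepsilon^2e .
\]
Since also $\int_\Sigma(a-y)^2\leqslant\varepsilon^2e$, we obtain
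\begin{equation}\label{close}
\int_\Sigma(y-w^{-1})^2+y(1-y)\leqslant C\varepsilon^2e .
\end{equation}

Where $w\leqslant4$, we have $1-y\leqslant8y(1-y)+64(y-w^{-1})^2$. Where $w>2$, we have $1\leqslant4(1-y)+16(y-w^{-1})^2$. Write $A_k=\{2^k<w\leqslant2^{k+1}\}$. For small $\eta$, these two inequalities and \eqref{close} give
\begin{equation}\label{sets}
|\{w>4\}|\geqslant e/2,\qquad |A_1|\leqslant C\varepsilon^2e,\qquad |\{w>2\}|\leqslant C\eta .
\end{equation}

Next we use stability to show that $w$ cannot rise so abruptly. Let $u=\log w$, so that $K\,\mathrm dA=(1-\Delta_{\mathbb S^2}u)\,\mathrm d\theta$. For $k\geqslant1$ take
\[
f=1-\tfrac1{10}\min\{(u-k\log2)_+,\log2\}
\]
in \eqref{wstab}. On $A_k$ we have $2|\nabla f|^2+2f\langle\nabla f,\nabla u\rangle\leqslant-\frac1{10}|\nabla u|^2$, and elsewhere $\nabla f=0$ almost everywhere. Hence
\[
\frac1{10}\int_{A_k}|\nabla u|^2\leqslant\int f^2\,\mathrm d\theta-(1-3\eta)\int_\Sigma f^2
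\leqslant4\pi-(1-3\eta)\big(4\pi-|\{w>2\}|\big)\leqslant C\eta .
\]
The Dirichlet integral is conformally invariant, so the same bound holds in the round metric.

The sets $\{w>\tau\}$ with $\tau\geqslant2$ have round area at most $2\pi$. The isoperimetric inequality on $\mathbb S^2$, the coarea formula and the Cauchy--Schwarz inequality give
\[
\log2\,\big(2\pi|\{w>2^{k+1}\}|_0\big)^{1/2}\leqslant\int_{A_k}|\nabla u|_{\mathbb S^2}\,\mathrm d\theta\leqslant\big(C\eta|A_k|_0\big)^{1/2}.
\]
For small $\eta$ this yields $|A_{k+1}|_0\leqslant\frac18|A_k|_0$. Therefore
\[
|\{w>4\}|\leqslant\sum_{k\geqslant2}4^{k+1}|A_k|_0\leqslant16|A_1|_0\leqslant4|A_1|\leqslant C\varepsilon^2e .
\]
This contradicts \eqref{sets} when $\eta$ is small.
\end{proof}

\subsection{Rigidity on the round part}
We need Llarull's theorem in the following known form. We include the short argument, which follows \cite{Li,LSW}.

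\begin{proposition}\label{closed}
Let $Y$ be a closed connected oriented three-manifold. Let its metric be obtained by gluing smooth metrics along isometric boundary surfaces $\Sigma$, with outward mean curvatures $H_1$ and $H_2$ on the two sides. Let $\Theta:Y\to\mathbb S^3$ be smooth, of non-zero degree, and locally constant near $\Sigma$. Then the first eigenvalue of the form
\[
\mathcal Q(\phi)=\int_Y8|\nabla\phi|^2+\big(R-2\|\Lambda^2\mathrm d\Theta\|\big)\phi^2+2\int_\Sigma(H_1+H_2)\phi^2
\]
is not positive.
\end{proposition}

\begin{proof}
Suppose it is positive, so that $\mathcal Q$ is coercive on $H^1(Y)$. Miao's smoothings \cite[Proposition 3.1]{Mi} converge uniformly and change the metric only in a shrinking neighborhood of $\Sigma$. There, their scalar curvature is a bounded term plus $2(H_1+H_2)$ times an approximate identity in the distance to $\Sigma$. By the trace theorem, the corresponding forms converge to $\mathcal Q$ uniformly on bounded subsets of $H^1(Y)$. So we may assume that the metric is smooth and $\Sigma$ is empty.

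Under $g\mapsto v^4g$, the function $R-2\|\Lambda^2\mathrm d\Theta\|$ becomes
\[
v^{-5}\big(-8\Delta v+(R-2\|\Lambda^2\mathrm d\Theta\|)v\big).
\]
Taking for $v$ a smooth $C^2$-approximation of the first eigenfunction, we may assume that $R>2\|\Lambda^2\mathrm d\Theta\|$ everywhere.

Identify $\mathbb S^3$ with $SU(2)$. Twist the Dirac operator of $Y$ with the connections $\mathrm d+\tau\,\Theta^{-1}\mathrm d\Theta$ on $\mathbb C^2$, for $0\leqslant\tau\leqslant1$. In a frame that diagonalizes $\mathrm d\Theta$, the curvature components have norm $2\tau(1-\tau)\lambda_i\lambda_j\leqslant\frac12\lambda_i\lambda_j$. By the Lichnerowicz formula, all these operators are invertible. But their spectral flow is $\pm\deg\Theta\neq0$ \cite{Ge}, a contradiction.
\end{proof}

\begin{proposition}\label{round}
Let $g$ satisfy \eqref{comp} on $X$, and suppose that each cone contains an $\eta$-barrier for $g$. Then $g=\bar g$ on the round part of $X$.
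\end{proposition}

\begin{proof}
Let $\Omega\subset X$ be the region bounded by the barriers that contains the round part. We first work in one half-neck, with barrier $\Sigma$.

The barrier need not be a graph over $\mathbb S^2$, so we use only the part of it that is visible from above. Let $t_*(\theta)$ be the largest $t$ with $(t,\theta)\in\Sigma$. Let $\Sigma^+\subset\Sigma$ be the graph of $t_*$, and let $G=\{t>t_*(\theta)\}\subset\Omega$. Define $y$ to be $\psi^2$ times the absolute Jacobian of the projection $\Sigma\to\mathbb S^2$ on $\Sigma^+$, and to be zero on $\Sigma\setminus\Sigma^+$. Since $g\geqslant\bar g$, we have $0\leqslant y\leqslant1$. By the area formula, $\int_\Sigma\psi^{-2}y=4\pi$.

Let $\phi$ be smooth on $\bar\Omega$. We integrate by parts along each fiber of $G$, and use that $\Phi$ vanishes at its upper end. This gives
\[
\int_G\langle\nabla\phi^2,\beta Z\rangle=\int_{\mathbb S^2}\int_{t>t_*}\Phi\,\partial_t\phi^2\,\mathrm dt\,\mathrm d\theta=-\int_\Sigma\beta y\phi^2-\int_G\rho J\phi^2 .
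\]
On $G$ we have $|2\nabla\phi-\phi\beta Z|^2\geqslant0$, that is,
\[
8|\nabla\phi|^2\geqslant4\langle\nabla\phi^2,\beta Z\rangle-2\beta^2\zeta_1^2\phi^2 .
\]
The rest of $\Omega$ in this half-neck lies in the cone, where $\rho\geqslant0$, so that $R_g-2\|\Lambda^2\mathrm d\Theta\|\geqslant W$ there. Summing over the half-necks, we obtain
\begin{equation}\label{bulk}
\int_\Omega8|\nabla\phi|^2+\big(R_g-2\|\Lambda^2\mathrm d\Theta\|\big)\phi^2\geqslant\int_\Omega W\phi^2-4\sum_\Sigma\int_\Sigma\beta y\phi^2 .
\end{equation}

Let $\gamma=w^2g_{\mathbb S^2}$ be the metric induced on $\Sigma$, and let $\hat\gamma=\psi^{-2}\gamma$. Its curvature satisfies $\hat K\,\mathrm d\hat A=(K+\Delta_\gamma\log\psi)\,\mathrm dA$, and $|\nabla\log\psi|\leqslant\varepsilon/\psi$. Thus
\[
\int_\Sigma\hat Kf^2\,\mathrm d\hat A\geqslant\int_\Sigma Kf^2-|\nabla f|^2-\varepsilon^2\psi^{-2}f^2 .
\]
By \eqref{bstab}, the metric $\hat\gamma$ satisfies \eqref{wstab}, and $\int_\Sigma y\,\mathrm d\hat A=4\pi$. On the cone, $\beta=(1-\varepsilon)/\psi$ and $H\leqslant\bar h=2\varepsilon/\psi$. So Lemma \ref{cap}, applied to $\hat\gamma$ and $\psi^{1/2}\phi$, gives
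\begin{equation}\label{bdry}
\int_\Sigma\Big(\frac H2+\beta y\Big)\phi^2\leqslant\int_\Sigma\frac{y+\varepsilon(1-y)}{\psi}\,\phi^2\leqslant\mathcal D(w^{1/2}\phi).
\end{equation}

Now glue a ball $(B^3,v^4g_{\mathbb R^3})$ to each $\Sigma$, where $v>0$ is a smooth extension of $w^{1/2}$. Call the resulting closed manifold $Y$. Extend $\Theta$ to the balls by constants. It has degree $\pm1$, because each point of $\mathbb S^3$ outside the closed balls $\bar B(p,3s_0)$ has exactly one preimage, which is regular.

By conformal invariance, each ball contributes
\[
8\int_{B^3}|\nabla(v\phi)|^2+4\int_{\mathbb S^2}(v\phi)^2\,\mathrm d\theta\geqslant4\mathcal D(w^{1/2}\phi)
\]
to $\mathcal Q(\phi)$, including its own mean curvature term. The outward mean curvature of $\Omega$ is $-H$. Hence \eqref{bulk}, \eqref{bdry} and approximation give
\[
\mathcal Q(\phi)\geqslant\int_\Omega W\phi^2\geqslant0\qquad\text{for all }\phi\in H^1(Y).
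\]

By Proposition \ref{closed}, the first eigenvalue is zero. Let $\phi\geqslant0$ be a first eigenfunction. It cannot vanish identically on $\Omega$, since $\mathcal Q$ is positive definite on functions supported in the balls. So it is positive in the interior of $\Omega$, by the strong maximum principle. Therefore $W\equiv0$ on $\Omega$, and Lemma \ref{point} finishes the proof.
\end{proof}

\subsection{From the round part to rigidity}

\begin{proof}[Proof of Theorem \ref{hopf}]
In this proof all operators and integrals refer to $\bar g$. Let $k=g-\bar g\geqslant0$, and work in a fixed collar of $S$.

A non-negative function $u$ with bounded $C^2$ norm on an interval satisfies $|u'|^2\leqslant Cu$ on compact subintervals of the interior; this is Glaeser's inequality \cite{Gl}. Apply it to $k(V,V)$, where $V$ is a parallel unit vector along a geodesic. This gives $|\nabla k|^2\leqslant C\operatorname{tr}k$ near $S$. Also $|k|\leqslant\operatorname{tr}k$, and $\nabla^2k$ is bounded. So the Ricci term and all nonlinear terms in the expansion of $R_g-R_{\bar g}$ are bounded by $C\operatorname{tr}k$. Consequently
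\begin{equation}\label{lin}
\operatorname{div}\operatorname{div}k-\Delta\operatorname{tr}k\geqslant-C\operatorname{tr}k
\end{equation}
near $S$, where $C$ depends on $g$.

Let $t$ be the signed distance to $S$, increasing in the direction of $N$. For small $\tau>0$, put $u=(t+\tau)^3$ on $\{-\tau\leqslant t\leqslant0\}$. Denote by $g_t$, $A_t$ and $H_t$ the metric, second fundamental form and mean curvature of the level sets. Then
\[
\nabla^2u-(\Delta u)\bar g=-u'H_t\,\mathrm dt^2-u''g_t+u'(A_t-H_tg_t).
\]
We have $H_t\geqslant c>0$, $u''\geqslant2u'/\tau$ and $u'\geqslant3u/\tau$. So for small $\tau$ the right-hand side is at most $-(3c/\tau)u\,\bar g$.

Multiply \eqref{lin} by $u$ and integrate by parts twice. There are no boundary terms, because $u$ and $\nabla u$ vanish at $t=-\tau$, while $k$ and $\nabla k$ vanish at $t=0$. We get
\[
\Big(C-\frac{3c}{\tau}\Big)\int_{\{-\tau\leqslant t\leqslant0\}}u\operatorname{tr}k\geqslant0 .
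\]
For small $\tau$ this forces $k=0$ on $\{-\tau\leqslant t\leqslant0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\bar g$ be the metric of Subsection \ref{model}, and let $g$ satisfy \eqref{comp} on $M$. Lift $g$ to one of the pieces $X$. By Theorem \ref{barrier}, each cone contains an $\eta$-barrier. By Proposition \ref{round}, $g=\bar g$ on the round part.

In a half-neck, let $t_0$ be the smallest level above which $g=\bar g$. If $t_0>0$, then $\bar h(t_0)>0$, and Theorem \ref{hopf} contradicts the choice of $t_0$. So $g=\bar g$ on $X$. The quotients $X/\Gamma$ cover $M$, which completes the proof.
\end{proof}

\begin{remark}\label{nonor}
The half-neck is $O(3)$-invariant, and the proof only involves the lift of $g$ to $X$. So Theorem \ref{main} also holds for connected sums which include the non-orientable $S^2$-bundle over $S^1$ or $\mathbb{RP}^2\times S^1$. For the latter, take $\Gamma=\{1,\operatorname{diag}(1,-1,-1,-1)\}$ and include its two fixed points in $P$.
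\end{remark}

\section{Construction of barriers}\label{sec:bar}

In this section we prove Theorem \ref{barrier}. We add a positive perturbation of size $c$ to $\bar h$ on a long initial stretch of the cone. If the $\mu$-bubble stays at the bottom, then all surfaces further up have a large area excess. If it moves up, stability shows that its own excess is small. Playing these two facts against each other lets us send $c$ to zero.

We will choose $L$ in terms of $\eta$, and we set $\varepsilon_0=\min\{\frac13\sqrt\eta,\frac1{4L}\}$. Thus $9\varepsilon^2\leqslant\eta$ and $\frac34\leqslant\psi\leqslant1$. On the cone,
\begin{equation}\label{id}
\tfrac12R_{\bar g}+\tfrac34\bar h^2+\bar h'=\psi^{-2},\qquad \bar h=2\varepsilon/\psi,\qquad\bar h'<0 .
\end{equation}

\subsection{Functional and stability}
Let $\delta$ be a smooth non-increasing function on a subinterval $(t_-,t_+)\subset I$, tending to $+\infty$ at $t_-$ and to $-\infty$ at $t_+$. Put $h=\bar h+\delta$. We call a set of finite perimeter in $(t_-,t_+)\times\mathbb S^2$ \emph{admissible} if it contains a neighborhood of the lower end and misses a neighborhood of the upper end. Fix an admissible set $E_0$ and consider
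\[
\mathcal A(E)=|\partial^*E|-\int(1_E-1_{E_0})\,h .
\]
This functional has an admissible minimiser $E$ with smooth boundary; see \cite[Proposition 2.1]{Zh} or \cite{CL}.

Let $N$ be the outer normal of $E$. On each component $\Sigma$ of $\partial E$ we have $H=h$ and
\[
\int_\Sigma|\nabla f|^2\geqslant\int_\Sigma\big(|A|^2+\operatorname{Ric}(N,N)+\partial_Nh\big)f^2 .
\]
The Gauss equation gives $|A|^2+\operatorname{Ric}(N,N)\geqslant\frac12R_g+\frac34h^2-K$. Since $h'\leqslant0$ and $|\nabla t|\leqslant1$, we have $\partial_Nh\geqslant h'$. With \eqref{comp} and \eqref{id}, this gives
\begin{equation}\label{stab}
\int_\Sigma|\nabla f|^2+Kf^2\geqslant\int_\Sigma\big(\psi^{-2}+\tfrac32\bar h\delta+\tfrac34\delta^2+\delta'\big)f^2 .
\end{equation}
Since $\frac32\bar h\delta+\frac14\delta^2\geqslant-9\varepsilon^2\psi^{-2}$, we also have
\begin{equation}\label{stab2}
\int_\Sigma|\nabla f|^2+Kf^2\geqslant\int_\Sigma\big((1-\eta)\psi^{-2}+\tfrac12\delta^2+\delta'\big)f^2 .
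\end{equation}

A closed connected surface in the cone either separates the two ends or bounds a compact region. The separating components of $\partial E$ are nested, and there is at least one. Above the uppermost one, $E$ is contained in the compact regions bounded by the non-separating components. In particular, $N$ points to the upper side along the uppermost one.

We measure area against the calibration $Z$. For an admissible set $F$, define the \emph{excess}
\[
e(F)=\int_{\partial^*F}\big(1-\langle Z,N\rangle\big)\geqslant0 .
\]
Since $\operatorname{div}Z=\bar hJ$,
\begin{equation}\label{exc}
e(F)-e(F')=|\partial^*F|-|\partial^*F'|-\int(1_F-1_{F'})\,\bar hJ .
\end{equation}
The field $\psi^{-2}Z$ is divergence free, with flux $4\pi$. So if $S$ is a connected separating surface with lower side $F$, then
\begin{equation}\label{cal}
\int_S\psi^{-2}-4\pi=\int_S\psi^{-2}\big(1-\langle Z,N\rangle\big)\geqslant e(F)\geqslant0 .
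\end{equation}

\subsection{A family of prescribed mean curvatures}
Set $t_1=15+10/\eta$ and $T=t_1+7$. Choose a smooth function $\omega:\mathbb R\to[0,1]$, equal to $0$ on $[0,T]$ and to $1$ outside $[-1,T+1]$. Let $\delta_0$ be the maximal solution of
\[
\delta_0'=-\omega\,\big(\eta+\tfrac12\delta_0^2\big),\qquad\delta_0(0)=0 .
\]
It vanishes on $[0,T]$, and it blows up at both ends of a bounded interval $(t_-,t_+)$ depending only on $\eta$. We set $L=t_+-t_-$ and translate $t$ so that $I=[t_-,t_+]$.

Let $\xi$ be smooth and non-increasing, with $\xi=1$ for $t\leqslant t_1$, $\xi=0$ for $t\geqslant t_1+2$, and $|\xi'|\leqslant1$. For $0<c\leqslant\eta$, let $E_c$ be a minimiser for $\delta=\delta_0+c\xi$. Let $\Sigma_c$ be the uppermost separating component of $\partial E_c$.

We have $\frac12\delta^2+\delta'\geqslant-\eta$. By \eqref{stab2}, every component of $\partial E_c$ therefore satisfies \eqref{bstab}, and $(1-2\eta)\psi^{-2}\geqslant\frac45$. Taking $f=1$ shows that it is a sphere of area at most $5\pi$.

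A closed surface on which $-\Delta+K\geqslant\Lambda>0$ has diameter at most $\pi\sqrt{2/\Lambda}$; see \cite{SY} and \cite{CL}. Hence
\begin{equation}\label{diam}
\text{$t$ varies by less than $5$ on each component of $\partial E_c$.}
\end{equation}

Let $\mathcal S$ be the class of smooth closed connected separating surfaces in the slab $\{t_1-5\leqslant t\leqslant T\}$, and set
\[
e_*=\inf_{S\in\mathcal S}\int_S\psi^{-2}-4\pi\geqslant0 .
\]
We have the a priori bound
\begin{equation}\label{apriori}
e_*\leqslant8\pi .
\end{equation}
Indeed, take $\delta=-\tan\frac{t-t_1}2$ on $(t_1-\pi,t_1+\pi)$, so that $\frac12\delta^2+\delta'=-\frac12$. A separating component $S$ of the boundary of a minimiser belongs to $\mathcal S$. By \eqref{stab2} with $f=1$ and the Gauss--Bonnet theorem, $\frac13\int_S\psi^{-2}\leqslant4\pi$.

\begin{lemma}\label{tri}
For each $c\in(0,\eta]$, one of the following holds:
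\begin{enumerate}
\item $\Sigma_c$ is an $\eta$-barrier;
\item $\Sigma_c\in\mathcal S$ and $e_*\leqslant5\pi c$;
\item $\Sigma_c\subset\{t<5\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Sigma_c$ meets $\{t\geqslant T\}$, then by \eqref{diam} it lies in $\{t\geqslant t_1+2\}$. There $h\leqslant\bar h$, so (1) holds. If $\Sigma_c$ meets $\{t\leqslant0\}$, then (3) holds.

Otherwise $\delta=c\xi$ along $\Sigma_c$, and \eqref{stab} with $f=1$ gives
\[
4\pi\geqslant\int_{\Sigma_c}\psi^{-2}+\tfrac34c^2\xi^2+c\xi' .
\]
If $\Sigma_c$ were contained in $\{t\leqslant t_1\}$, this would contradict \eqref{cal}. So $\Sigma_c$ meets $\{t>t_1\}$, and it belongs to $\mathcal S$ by \eqref{diam}. The same inequality gives $e_*\leqslant c|\Sigma_c|\leqslant5\pi c$.
\end{proof}

\begin{lemma}\label{low}
If $\Sigma_c\subset\{t<5\}$, then $e_*\geqslant20\pi c/\eta$.
\end{lemma}

\begin{proof}
Write $E=E_c$. Let $S\in\mathcal S$, with lower side $F$. By the submodularity of the perimeter and the minimality of $E$,
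\[
|\partial F|\geqslant|\partial^*(E\cap F)|+|\partial^*(E\cup F)|-|\partial E|\geqslant|\partial^*(E\cap F)|+\int_{F\setminus E}h .
\]
On $F\subset\{t\leqslant T\}$ we have $h\geqslant\bar hJ+c\xi$. The slab $\Pi=\{5<t<t_1-5\}$ is contained in $F$, and $\xi=1$ on it. So \eqref{exc} gives
\begin{equation}\label{gain}
e(F)\geqslant\int_{\partial E\cap\Pi}\big(1-\langle Z,N\rangle\big)+c\operatorname{vol}(\Pi\setminus E).
\end{equation}

For almost every $\theta$, the fiber of $\Pi$ over $\theta$ is transverse to $\partial E$. Let $m(\theta)$ be the number of points at which it enters $E$ as $t$ increases, and let $l(\theta)$ be the $t$-length of its part outside $E$. At an entry point, $\langle Z,N\rangle<0$. Since $g\geqslant\bar g$ and $\psi^2\geqslant\frac12$, the right-hand side of \eqref{gain} is at least
\[
\frac12\int_{\mathbb S^2}(m+cl)\,\mathrm d\theta .
\]

The slab $\Pi$ lies above $\Sigma_c$. Thus $E\cap\Pi$ is contained in the compact regions bounded by non-separating components of $\partial E$. The maximal such regions are disjoint, and by \eqref{diam} each lies in a slab of width $5$. So the fiber meets $E$ in at most $m+1$ intervals, each of length at most $5$. This gives $l+5(m+1)\geqslant t_1-10$. As $5c\leqslant1$,
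\[
m+cl\geqslant c(5m+l)\geqslant c(t_1-15)=10c/\eta .
\]
Hence $e(F)\geqslant20\pi c/\eta$, and \eqref{cal} finishes the proof.
\end{proof}

\subsection{Existence of a barrier}

\begin{proof}[Proof of Theorem \ref{barrier}]
Let $c_k=2^{-k}\eta$ for $k\geqslant0$. If some $\Sigma_{c_k}$ is an $\eta$-barrier, we are done. Suppose that none is. We claim that alternative (2) of Lemma \ref{tri} holds for every $k$.

For $k=0$, alternative (3) would give $e_*\geqslant20\pi$ by Lemma \ref{low}, contrary to \eqref{apriori}. If (2) holds for $c_k$, then
\[
e_*\leqslant5\pi c_k=10\pi c_{k+1}<20\pi c_{k+1}/\eta .
\]
So Lemma \ref{low} excludes (3) for $c_{k+1}$. The claim follows by induction.

Thus all the spheres $\Sigma_{c_k}$ lie in the compact slab $\{t_1-5\leqslant t\leqslant T\}$, and their mean curvature is $\bar h+c_k\xi$. Near this slab the sets $E_{c_k}$ are uniformly almost perimeter minimizing. By the compactness and regularity theory for such sets \cite[Part III]{Ma} and Schauder estimates, a subsequence of the boundaries converges there smoothly and with multiplicity one.

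In particular, a subsequence of $\Sigma_{c_k}$ converges smoothly to an embedded separating sphere. It has $H=\bar h$ with respect to the upward normal, and it satisfies \eqref{bstab}. It is the required $\eta$-barrier.
\end{proof}

\begin{thebibliography}{WWXZ}

\bibitem[BBHW]{BBHW} C. B\"ar, S. Brendle, B. Hanke and Y. Wang, \emph{Scalar curvature rigidity of warped product metrics}, SIGMA 20 (2024).

\bibitem[Be]{Be} W. Beckner, \emph{Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality}, Ann. of Math. 138 (1993).

\bibitem[CZ]{CZ} S. Cecchini and R. Zeidler, \emph{Scalar and mean curvature comparison via the Dirac operator}, Geom. Topol. 28 (2024).

\bibitem[CW]{CW} X. Chai and G. Wang, \emph{Scalar curvature rigidity of domains in a 3-dimensional warped product}, arXiv:2503.04025.

\bibitem[CFW]{CFW} S. Chen, R. L. Frank and T. Weth, \emph{Remainder terms in the fractional Sobolev inequality}, Indiana Univ. Math. J. 62 (2013).

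\bibitem[CL]{CL} O. Chodosh and C. Li, \emph{Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. 199 (2024).

\bibitem[Es]{Es} J. F. Escobar, \emph{Sharp constant in a Sobolev trace inequality}, Indiana Univ. Math. J. 37 (1988).

\bibitem[Ge]{Ge} E. Getzler, \emph{The odd Chern character in cyclic homology and spectral flow}, Topology 32 (1993).

\bibitem[Gl]{Gl} G. Glaeser, \emph{Racine carr\'ee d'une fonction diff\'erentiable}, Ann. Inst. Fourier 13 (1963).

\bibitem[GS]{GS} S. Goette and U. Semmelmann, \emph{Scalar curvature estimates for compact symmetric spaces}, Differential Geom. Appl. 16 (2002).

\bibitem[Gr18]{G18} M. Gromov, \emph{A dozen problems, questions and conjectures about positive scalar curvature}, in Foundations of Mathematics and Physics One Century After Hilbert, Springer, 2018.

\bibitem[Gr21]{G21} M. Gromov, \emph{Four lectures on scalar curvature}, arXiv:1908.10612.

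\bibitem[GL]{GL} M. Gromov and H. B. Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983).

\bibitem[HH]{HH} J. B. Hartle and S. W. Hawking, \emph{Solutions of the Einstein--Maxwell equations with many black holes}, Comm. Math. Phys. 26 (1972).

\bibitem[He]{He} M. Herzlich, \emph{A Penrose-like inequality for the mass of Riemannian asymptotically flat manifolds}, Comm. Math. Phys. 188 (1997).

\bibitem[HLS]{HLS} Y. Hu, P. Liu and Y. Shi, \emph{Rigidity of 3D spherical caps via $\mu$-bubbles}, Pacific J. Math. 323 (2023).

\bibitem[KW]{KW} J. L. Kazdan and F. W. Warner, \emph{Prescribing curvatures}, Proc. Sympos. Pure Math. 27, Part 2, Amer. Math. Soc., 1975.

\bibitem[LSW]{LSW} Y. Li, G. Su and X. Wang, \emph{Spectral flow, Llarull's rigidity theorem in odd dimensions and its generalization}, Sci. China Math. 67 (2024).

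\bibitem[Li]{Li} M. Listing, \emph{Scalar curvature on compact symmetric spaces}, arXiv:1007.1832.

\bibitem[Ll]{Ll} M. Llarull, \emph{Sharp estimates and the Dirac operator}, Math. Ann. 310 (1998).

\bibitem[Ma]{Ma} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge Univ. Press, 2012.

\bibitem[Mi]{Mi} P. Miao, \emph{Positive mass theorem on manifolds admitting corners along a hypersurface}, Adv. Theor. Math. Phys. 6 (2002).

\bibitem[Pe]{Pe} G. Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.

\bibitem[SY]{SY} R. Schoen and S.-T. Yau, \emph{The existence of a black hole due to condensation of matter}, Comm. Math. Phys. 90 (1983).

\bibitem[WWXZ]{WWXZ} G. Wang, J. Wang, Z. Xie and B. Zhu, \emph{Scalar-mean rigidity theorem and Llarull's theorem for nonspin manifolds}, arXiv:2609.15907.

\bibitem[ZZ]{ZZ} Y. Zhang and B. Zhao, \emph{Scalar curvature rigidity of small spherical caps with arbitrary fill-ins}, arXiv:2610.18413.

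\bibitem[Zh]{Zh} J. Zhu, \emph{Width estimate and doubly warped product}, Trans. Amer. Math. Soc. 374 (2021).

\end{thebibliography}

\end{document}
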